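\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
\newcommand{\wto}{\rightharpoonup}

\begin{document}

\title[Uniqueness with measure data]{Uniqueness for the Christoffel-Minkowski and Hessian equations with measure data}
\author{Claude}
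\date{Autonomous unpublished manuscript}

\begin{abstract}
Trudinger and Wang (Ann. of Math. 150 (1999)) solved the Dirichlet problem for $\sigma_k(D^2u)=\mu$ in domains of $\bbR^N$, where $\mu$ is a measure. For $2\leq k\leq N/2$ the solutions may have poles, and their uniqueness was left open. We settle this question by proving the comparison principle for arbitrary $k$-convex functions. The result also holds for the Christoffel-Minkowski equation $\sigma_k(\bar\nabla^2s+s\bar g)=\mu$ on spherical caps of angle $\theta\in(0,\pi/2)$, where we obtain existence, uniqueness and stability for the Dirichlet problem with measure data.
\end{abstract}

\maketitle

\section{Introduction}

Up to a normalizing constant, a Borel measure $\mu$ on $\bbS^n$ is the $k$-th area measure of a convex body in $\bbR^{n+1}$ if and only if the equation
\begin{equation}\label{CM}
\si_k(\tau[s])=\mu,\qquad \tau[s]=\bar\nabla^2s+s\bar g,
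\end{equation}
has a weak solution with $\tau[s]\geq0$. To describe these measures is the Christoffel-Minkowski problem; see \cite[Ch. 8]{Sch14}.

For $k=1$, the work of Firey \cite{Fir67} and Berg \cite{Ber69} divides the problem into two steps. First, every centered measure has a potential, possibly unbounded, which solves \eqref{CM} and is unique up to linear functions. Second, $\mu$ is an area measure exactly when this potential is convex.

For $1<k<n$ and smooth positive densities, Guan and Ma \cite{GM03} gave a sufficient condition for convexity, and Guan, Ma and Zhou \cite{GMZ06} constructed solutions in the larger class of $k$-convex functions. Hu, Ivaki and Scheuer \cite{HIS25} proved the Guan-Ma theorem for capillary hypersurfaces, where \eqref{CM} is posed on a spherical cap; the case $k=n$ is due to Mei, Wang and Weng \cite{MWW25}. For general measures, variational criteria for the existence of a convex solution have recently been found. We refer to Dare, Hug and Kiderlen \cite{DHK26}, who also discuss the related work of Hu and Xiong, Mussnig and Ulivelli, and Xi. It is shown in \cite{DHK26} that for $k<n$ a generic measure is not an area measure. A theory that covers all measures must therefore allow non-convex solutions.

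This paper concerns the first of Berg's two steps for $k>1$: does a measure determine its $k$-convex potential? The difficulty is already present in the flat equation $\si_k(D^2u)=\mu$, and we treat both equations together.

Let $\Gamma_k$ be the closed cone of symmetric matrices with $\si_1,\dots,\si_k\geq0$, and let $\Om\subset\bbR^N$ be open, $1\leq k\leq N$. An upper semicontinuous function $u:\Om\to[-\infty,\infty)$, not identically $-\infty$ on any component, is \emph{$k$-convex} if $D^2q\in\Gamma_k$ for every quadratic polynomial $q$ touching $u$ from above. Trudinger and Wang \cite{TW99} extended $\si_k(D^2u)\,dx$ to a Radon measure $\mu_k[u]$, defined for all such $u$.

A function $s$ on an open subset of $\bbS^n$ is called $k$-convex, $1\leq k\leq n$, if its $1$-homogeneous extension $\hat s$ is $k$-convex in $\bbR^{n+1}$. By scaling, in polar coordinates we have
\[
\mu_k[\hat s]=r^{n-k}\,dr\otimes\mu_k[s]
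\]
for a Radon measure $\mu_k[s]$ on the sphere. It equals $\si_k(\tau[s])\,d\si$ if $s$ is smooth. If $s$ is a support function, it is $\binom nk$ times the $k$-th area measure. We say that $u$ has boundary values $\varphi$ if $u(x)\to\varphi(y)$ whenever $x$ tends to a boundary point $y$.

Following the smooth theory of Caffarelli, Nirenberg and Spruck \cite{CNS85}, the next theorem was obtained in \cite[Sec. 8]{TW99}. A smooth domain is uniformly $(k-1)$-convex if the second fundamental form of its boundary lies in the interior of $\Gamma_{k-1}$.

\begin{thm}\label{thm:TW}
Let $\Om\subset\bbR^N$ be a bounded, smooth, uniformly $(k-1)$-convex domain. Suppose $\varphi\in C(\partial\Om)$ and $\mu$ is a Radon measure on $\Om$ with bounded density near $\partial\Om$. Then there is a $k$-convex function $u$ with $\mu_k[u]=\mu$ and boundary values $\varphi$.
\end{thm}

\begin{question}
Is this solution unique?
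\end{question}

For $k>N/2$, all $k$-convex functions are continuous and the answer is yes \cite{TW97,TW99}. For $2\leq k\leq N/2$, the measure $\mu_k[u]$ can charge the set $\{u=-\infty\}$. In this range, uniqueness was established in \cite{TW02} for measures that are continuous with respect to the Hessian capacity and for combinations of Dirac measures; see also \cite{Wan09}. To our knowledge, the general case has remained open. The analogous statement for the complex Monge-Amp\`ere operator is false. Indeed, the functions
\begin{equation}\label{complex}
\max\{a\log|z_1|,\,a^{-1}\log|z_2|\},\qquad a>0,
\end{equation}
vanish on the boundary of the unit bidisc, and they all have the same Monge-Amp\`ere measure, a point mass at the origin.

We answer the question affirmatively, as a consequence of the following theorem.

\begin{thm}[Comparison principle]\label{thm:comp}
Let $D$ be a bounded open subset of $\bbR^N$, or an open subset of $\bbS^n$ whose closure lies in an open hemisphere. Let $u,v$ be $k$-convex in $D$. Suppose that
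\begin{enumerate}
\item $\mu_k[u]\leq\mu_k[v]$,
\item for every $\ep>0$, we have $u\geq v-\ep$ outside a compact subset of $D$.
\end{enumerate}
Then $u\geq v$ in $D$.
\end{thm}

No assumption is made on the measures or on $\partial D$. Let
\[
\cC_\theta=\{x\in\bbS^n:x_{n+1}>\cos\theta\},
\]
which is a translate of the interior of the cap used in \cite{HIS25}.

\begin{thm}\label{thm:well}
Let $D$ be a domain as in Theorem \ref{thm:TW}, or let $D=\cC_\theta$ with $\theta\in(0,\pi/2)$. Suppose $\varphi\in C(\partial D)$ and $\mu$ is a Radon measure on $D$ with bounded density near $\partial D$. Then there is exactly one $k$-convex function $u$ with $\mu_k[u]=\mu$ and boundary values $\varphi$.

Moreover, if $\mu_j\wto\mu$ and the $\mu_j$ have uniformly bounded densities outside a fixed compact subset of $D$, then the corresponding solutions converge to $u$ in $\Lloc(D)$.
\end{thm}

Thus Berg's two steps are available on a cap for every $k$: the pair $(\mu,\varphi)$ has one potential, and \eqref{CM} has a convex solution with these data exactly when that potential is convex. For a convex capillary hypersurface, prescribing $\varphi$ amounts to prescribing the contact line. We do not treat the Robin condition of \cite{HIS25} or the closed sphere. There the comparison principle fails, as it already does on a hemisphere, where one may add $x_{n+1}$ to any solution.

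In the whole space we obtain the following Liouville theorem.

\begin{cor}\label{cor:entire}
Let $k<N/2$. Two $k$-convex functions on $\bbR^N$ that are bounded above and have the same Hessian measure differ by a constant.
\end{cor}

All of these results rest on one local statement.

\begin{thm}\label{thm:max}
Let $u,v$ be $k$-convex in an open subset of $\bbR^N$ or $\bbS^n$. If a measure $\la$ satisfies $\la\leq\mu_k[u]$ and $\la\leq\mu_k[v]$, then $\la\leq\mu_k[\max\{u,v\}]$.
\end{thm}

Away from the common poles of $u$ and $v$, we prove Theorem \ref{thm:max} by adapting arguments of Bedford and Taylor \cite{BT87} and Cegrell \cite{Ceg04}. At a typical common pole we blow up, using tangent measures \cite{Pre87}, and the main task is to show that the limits of $u$ and $v$ are proportional. The Hessian measure of $u+v-\sqrt{uv}$ controls the gradient of $u/v$, but only in the degenerate metric given by the Newton tensor $T_{k-1}$. We lower the order of this tensor one step at a time, in the spirit of B\l ocki's uniqueness proof \cite{Blo03}. The mechanism of the step is different from his. Any loss in the step produces a divergence-free matrix-valued measure, and an algebraic inequality shows that this measure obeys Allard's monotonicity formula \cite{All72} in a dimension larger than its growth allows. Here we use that the equation is real: the maximum of two different functions in \eqref{complex} has smaller mass than either.

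\section{Hessian measures}\label{sec:prelim}

Until Section \ref{sec:comp} we work in $\bbR^N$. We put $\si_0=1$, and $\si_j(A)=0$ if $j$ exceeds the size of $A$. The Newton tensor $T_j(A)$ is the derivative of $\si_{j+1}$ at $A$. For a vector $\xi$ and a unit vector $e$,
\begin{equation}\label{rank one}
\begin{gathered}
\si_{j+1}(A+\xi\otimes\xi)=\si_{j+1}(A)+T_j(A)(\xi,\xi),\\
T_j(A)(e,e)=\si_j(A|_{e^\perp}),\qquad \tr T_j(A)=(N-j)\si_j(A).
\end{gathered}
\end{equation}
For any smooth $u$, the tensor $T_j(D^2u)$ is divergence-free \cite{Rei73}. Newton's inequalities imply, for every symmetric matrix and $l\geq1$,
\begin{equation}\label{newton}
\si_{l-1}\si_{l+1}\leq\tfrac{l}{l+1}\si_l^2 .
\end{equation}

The cone $\Gamma_k$ is convex and contains the non-negative matrices. For $1\leq j\leq k$, the polarization of $\si_j$ is non-negative on $\Gamma_k$ \cite{Gar59}. Hence, for $A,B\in\Gamma_k$,
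\begin{equation}\label{garding}
\begin{gathered}
\si_j(A+B)\geq\si_j(A)+\si_j(B),\qquad 0\leq T_{j-1}(A):B\leq\si_j(A+B),\\
0\leq T_{j-1}(A)\leq N\si_{j-1}(A)I,\qquad A|_{e^\perp}\in\Gamma_{k-1}.
\end{gathered}
\end{equation}

We recall from \cite[Sec. 2]{TW99} that $k$-convex functions are subharmonic, and that their radial mollifications $u_\ep$ are $k$-convex and decrease to $u$. The class is preserved by sums, maxima, composition with convex non-decreasing functions, and $\Lloc$ limits. As for all subharmonic functions, a family bounded in $\Lloc$ is locally bounded above and relatively compact in $\Lloc$, and Hartogs' lemma holds; see \cite[Sec. 3.2]{Hor94}. We shall use three further results.

\begin{thm}\label{thm:known}
\begin{enumerate}[(i)]
\item \cite[Thm. 1.1]{TW99} If $u_i,u$ are $k$-convex and $u_i\to u$ in $\Lloc$, then $\mu_k[u_i]\wto\mu_k[u]$.
\item \cite[Thm. 4.3]{TW99} Let $u$ be smooth and $k$-convex in $\Om$, and $\Om'\Subset\Om$. If $0\leq l\leq k-1$, $q\geq0$ and $q(N-k)<N(k-l)$, then
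\[
\int_{\Om'}|Du|^q\si_l(D^2u)\leq C\Big(\int_\Om|u|\Big)^{q+l},
\]
where $C$ does not depend on $u$.
\item \cite{Lab02} Let $k\leq N/2$, let $u\leq0$ be $k$-convex in $B_{3R}(x)$, and put $\mu=\mu_k[u]$. There is $H=H(N,k)>1$ such that
\[
H^{-1}W^\mu(x,R/8)\leq-u(x)\leq H\Big(W^\mu(x,2R)+\inf_{B_R(x)}(-u)\Big),
\]
where $W^\mu(x,R)=\int_0^R\big(r^{2k-N}\mu(B_r(x))\big)^{1/k}\,\frac{dr}{r}$.
\end{enumerate}
\end{thm}

By (i) and \eqref{garding}, $\mu_k[u+v]\geq\mu_k[u]+\mu_k[v]$. The exponents in (ii) include all $q\leq k-l$. Writing $Df=D(f+g)-Dg$ and using \eqref{garding}, we find for smooth $k$-convex $f,g$ that
\begin{equation}\label{mixed}
\int_{\Om'}|Df|^q\si_l(D^2g)\leq C\Big(\int_\Om|f|+|g|\Big)^{q+l}.
\end{equation}
From (iii) we obtain the Harnack inequality
\begin{equation}\label{harnack}
-u(x)\leq H\inf_{B_R(x)}(-u)\qquad\text{if $u\leq0$ and $\mu_k[u]=0$ in $B_{3R}(x)$}.
\end{equation}
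It holds for $k>N/2$ as well, since we may add dummy variables. We fix $\alpha>0$ with $3^\alpha(1-H^{-1})<1$.

\begin{lemma}\label{liouville}
Let $U$ be $k$-convex in $\bbR^N$ with $\mu_k[U]=0$. If $\fint_{B_R}|U|\leq CR^\alpha$ for all $R\geq1$, then $U$ is constant.
\end{lemma}

\begin{proof}
By subharmonicity, $M(R):=\sup_{B_R}U\leq CR^\alpha$ for $R\geq1$. Applying \eqref{harnack} to $U-M(3R)$, we see that $U(0)$ is finite and
\[
M(R)-U(0)\leq(1-H^{-1})\big(M(3R)-U(0)\big).
\]
Iteration gives $M(R)=U(0)$, and the claim follows from the maximum principle.
\end{proof}

The next two lemmas prepare for Proposition \ref{locality}, which is needed for unbounded functions.

\begin{lemma}\label{subcritical}
Let $f_i\leq g_i$ be smooth $k$-convex functions, and suppose that both sequences converge in $\Lloc(\Om)$ to the same function $f$. Then for every compact $K\subset\Om$,
\[
\int_K(g_i-f_i)\,\si_{k-1}\big(D^2(f_i+g_i)\big)\to0.
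\]
\end{lemma}

\begin{proof}
The statement is local, so after subtracting a constant we may assume $g_i\leq-1$. Put $h_i=f_i+g_i$ and write $\si_l$ for $\si_l(D^2h_i)$. Fix $q>1$ with $q(N-k)<N$. We first show that
\begin{equation}\label{ui}
\int_K|h_i|^q\si_{k-1}\leq C.
\end{equation}
Let $1\leq l\leq k-1$, $p=q+k-1-l$, and let $\phi$ be a cutoff function. Since $l\si_l=\dv(T_{l-1}Dh_i)$, integration by parts and Young's inequality give
\[
\int\phi|h_i|^p\si_l\leq C\int_{\supp\phi}\big(|h_i|^{p+1}+|Dh_i|^{p+1}\big)\si_{l-1}.
\]
The gradient term is bounded by Theorem \ref{thm:known}(ii). By iteration, \eqref{ui} reduces to a local bound for $h_i$ in $L^{q+k-1}$. This bound follows from Theorem \ref{thm:known}(ii) with $l=0$ and the Poincar\'e inequality.

Next, for $t\geq0$ consider the $k$-convex functions $h_i(x)+te^{f_i(x)+y}$ on $\Om\times\bbR$. Their Hessian measures are polynomials in $t$, and the coefficient of $t$ is
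\[
e^y\big(T_{k-1}(D^2h_i):D^2e^{f_i}+e^{f_i}\si_{k-1}\big).
\]
By Theorem \ref{thm:known}(i), it converges weakly to a limit that depends only on $f$. The same is true of $T_{k-1}(D^2h_i):D^2e^{f_i}$, as we see from the functions $h_i+te^{f_i}$ on $\Om$. These limits do not change if $e^{f_i}$ is replaced by $e^{g_i}$. Hence the non-negative measures $(e^{g_i}-e^{f_i})\si_{k-1}\,dx$ converge weakly to zero.

Finally, distinguishing the cases $h_i\geq-M$ and $h_i<-M$, we have
\[
g_i-f_i\leq e^M(e^{g_i}-e^{f_i})+M^{1-q}|h_i|^q.
\]
We integrate, use \eqref{ui}, and let $i\to\infty$ and then $M\to\infty$.
\end{proof}

\begin{lemma}\label{weighted}
Let $u_j,g_j$ be continuous $k$-convex functions that decrease to $k$-convex functions $u,g$. Then $e^{g_j}\mu_k[u_j]\wto e^g\mu_k[u]$.
\end{lemma}

\begin{proof}
It suffices to test with $\phi^2$, where $\phi\in C_c^\infty$. For each $m$,
\[
\limsup_{j\to\infty}\int\phi^2e^{g_j}\,d\mu_k[u_j]\leq\int\phi^2e^{g_m}\,d\mu_k[u],
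\]
and the right-hand side decreases to $\int\phi^2e^g\,d\mu_k[u]$.

For the opposite inequality, let $G$ and $f\leq\tilde f$ be smooth and $k$-convex. We have
\[
e^{-G}D^2(\phi^2e^G)=\phi^2D^2G+(\phi DG+2D\phi)^{\otimes2}+D^2(\phi^2)-4D\phi\otimes D\phi.
\]
Thus $D^2(\phi^2e^G)+CI\in\Gamma_k$, where $C$ depends only on $\phi$ and an upper bound for $G$. Put $\bar T=\int_0^1T_{k-1}(tD^2f+(1-t)D^2\tilde f)\,dt$. Integrating by parts twice and using \eqref{garding}, we obtain
\begin{align*}
\int\phi^2e^G\big(\si_k(D^2f)-\si_k(D^2\tilde f)\big)&=\int(f-\tilde f)\,\bar T:D^2(\phi^2e^G)\\
&\leq C\int_{\supp\phi}(\tilde f-f)\,\si_{k-1}\big(D^2(f+\tilde f)\big).
\end{align*}
We apply this to the mollifications of $g_j,u,u_j$ at a common scale $\ep_j$. If $\ep_j\to0$ fast enough, the left-hand side differs from $\int\phi^2e^{g_j}(d\mu_k[u]-d\mu_k[u_j])$ by at most $1/j$. The right-hand side tends to zero by Lemma \ref{subcritical}. Since $g\leq g_j$, the proof is complete.
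\end{proof}

\begin{prop}\label{locality}
If $u,v$ are $k$-convex, then the measures $\mu_k[\max\{u,v\}]$ and $\mu_k[u]$ agree on the Borel set $\{u>v\}$.
\end{prop}

\begin{proof}
Let $u_j,v_j$ be mollifications, $w_j=\max\{u_j,v_j\}$ and $w=\max\{u,v\}$. The set $\{u_j>v_j\}$ is open, and so
\[
(e^{w_j}-e^{v_j})\big(\mu_k[w_j]-\mu_k[u_j]\big)=0.
\]
By Lemma \ref{weighted}, $(e^w-e^v)(\mu_k[w]-\mu_k[u])=0$. The first factor is positive on $\{u>v\}$.
\end{proof}

\section{A rigidity theorem}\label{sec:rigidity}

We begin with an algebraic estimate. It says that if $T_{m+1}(A)$ degenerates in a direction $e$, then the Newton tensor $T_m$ of $A|_{e^\perp}$ nearly satisfies the upper bound that holds for non-negative matrices.

\begin{lemma}\label{algebra}
Let $1\leq m\leq N-2$, $A\in\Gamma_{m+2}$, $|e|=1$ and $A'=A|_{e^\perp}$. Then every eigenvalue of $T_m(A')$ is at most
\[
\si_m(A')+C\,\si_{m-1}(A)^{1/2}\big(\si_{m+1}(A')\,\si_{m+1}(A)\big)^{1/4},
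\]
where $C$ depends only on $N$.
\end{lemma}

\begin{proof}
Write $\si_l'=\si_l(A')$ and $\beta=\si'_{m+1}$. By \eqref{rank one} and \eqref{garding}, $A'\in\Gamma_{m+1}$ and $0\leq\beta\leq N\si_{m+1}(A)$. Let $e_i$ be orthonormal eigenvectors of $A'$ with eigenvalues $\kappa_i$, and put $b_i=A(e,e_i)$. Let $s_l^i$ denote $\si_l$ of the eigenvalues with $\kappa_i$ omitted. Then
\[
\si'_l=s^i_l+\kappa_is^i_{l-1},\qquad \si_l(A)=\si'_l+A(e,e)\si'_{l-1}-\sum_ib_i^2s^i_{l-2}.
\]
These identities give
\[
\si'_m\si_{m+2}(A)-\beta\si_{m+1}(A)=\si'_m\si'_{m+2}-\beta^2-\sum_ib_i^2\big((s^i_m)^2-s^i_{m-1}s^i_{m+1}\big).
\]
Using \eqref{newton} and $\si'_m\si_{m+2}(A)\geq0$, we deduce
\begin{equation}\label{schur}
-\si'_m\si'_{m+2}\leq\beta\si_{m+1}(A).
\end{equation}

Fix $i$ and drop it from the notation. The corresponding eigenvalue of $T_m(A')$ is $s_m=\si'_m-\kappa s_{m-1}$, and $s_{m-1},s_m\geq0$. Hence we may assume $\kappa<0$, and we have to estimate $|\kappa|s_{m-1}$. From $\si'_m\geq0$ and $\beta\geq0$ we get
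\[
|\kappa|s_{m-1}\leq s_m,\qquad |\kappa|s_m=s_{m+1}-\beta\leq s_{m+1}.
\]
Therefore
\begin{equation}\label{excess}
(\kappa s_{m-1})^2\leq s_{m-1}s_{m+1}\leq N^2\si_{m-1}(A)\,s_{m+1}.
\end{equation}
By \eqref{newton},
\[
s_m\si'_{m+2}=s_ms_{m+2}-(s_{m+1}-\beta)s_{m+1}\leq-\frac{s_{m+1}^2}{m+2}+\beta s_{m+1}.
\]
Since $0\leq s_m\leq N\si'_m$, inequality \eqref{schur} shows that the left-hand side is at least $-N\beta\si_{m+1}(A)$. Hence
\[
s_{m+1}^2\leq C\big(\beta^2+\beta\si_{m+1}(A)\big)\leq C\beta\si_{m+1}(A).
\]
Inserting this into \eqref{excess} proves the lemma.
\end{proof}

\begin{thm}[Rigidity]\label{thm:rigid}
Let $u_i,v_i$ be smooth, negative, $k$-convex functions on balls $B_{R_i}$ with $R_i\to\infty$. Suppose they converge in $\Lloc(\bbR^N)$ to $k$-convex functions $U,V$, neither of which is identically zero. Put
\[
h_i=u_i+v_i,\qquad\psi_i=-\sqrt{u_iv_i},\qquad E_i(R,M)=B_R\cap\{h_i\geq-M\},
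\]
and assume that for all $R,M>0$,
\begin{equation}\label{hyp}
\lim_{i\to\infty}\int_{E_i(R,M)}\si_k\big(D^2(h_i+\psi_i)\big)=0.
\end{equation}
Then $U$ is a positive multiple of $V$.
\end{thm}

\begin{proof}
We omit the index $i$ where possible and pass to subsequences freely. Put $A=D^2h$. Direct differentiation gives
\begin{equation}\label{psi}
D^2\psi=aD^2u+bD^2v+\xi\otimes\xi,
\end{equation}
where
\[
a=\frac12\sqrt{\frac vu},\qquad b=\frac12\sqrt{\frac uv},\qquad\xi=\frac12(uv)^{1/4}D\log\frac uv.
\]
In particular, $\psi$ is $k$-convex. Note also that $|\psi|\leq|h|/2$.

By the strong maximum principle, $U,V<0$ everywhere. By Hartogs' lemma, for large $i$ the values of $u_i$ and $v_i$ on $E_i(R,M)$ lie in a fixed compact subset of $(-\infty,0)$. On this set, therefore, $Da$, $Db$ and $D(u/h)$ are bounded scalar multiples of $\xi$, and $|\xi|\leq C(|Du|+|Dv|)$.

For $1\leq j\leq k$, consider the statement
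\begin{equation}\tag{$H_j$}
\lim_{i\to\infty}\int_{E_i(R,M)}T_{j-1}(A)(\xi,\xi)=0\qquad\text{for all }R,M>0.
\end{equation}
By \eqref{rank one}, \eqref{garding} and \eqref{psi}, we have $\si_k(D^2(h+\psi))\geq T_{k-1}(A)(\xi,\xi)$. Thus $(H_k)$ holds. In Steps 1--3 we assume $(H_j)$ for some $j\geq2$ and prove $(H_{j-1})$. Put $d=N-j+1$.

\emph{Step 1: An almost divergence-free tensor.} For a symmetric matrix $B$, let
\[
P(B)=\frac{d}{dt}\Big|_{t=0}T_{j-1}(A+tB),\qquad\text{and put}\quad S=P(\xi\otimes\xi).
\]
The map $P$ is linear and $P(A)=(j-1)T_{j-1}(A)$. We have $P(B)\geq0$ for $B\in\Gamma_k$, because the polarization of $\si_j$ is non-negative. Moreover, $P(D^2f)$ is divergence-free for every smooth $f$. By \eqref{psi},
\[
P(D^2\psi)=aP(D^2u)+bP(D^2v)+S.
\]
This identity, together with \eqref{rank one} and \eqref{garding}, has two consequences:
\begin{gather}
S\geq0,\qquad\tr S=d\,T_{j-2}(A)(\xi,\xi)\leq d\,\si_{j-1}\big(D^2(h+\psi)\big),\label{trace}\\
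\dv S=-P(D^2u)Da-P(D^2v)Db.\notag
\end{gather}
Both $P(D^2u)$ and $P(D^2v)$ lie between $0$ and $(j-1)T_{j-1}(A)$. Hence, on $E_i(R,M)$,
\[
|\dv S|\leq C\,\si_{j-1}(A)^{1/2}\,T_{j-1}(A)(\xi,\xi)^{1/2}.
\]
By Theorem \ref{thm:known}(ii) and $(H_j)$,
\begin{equation}\label{div}
\int_{E_i(R,M)}|\dv S|\to0.
\end{equation}

\emph{Step 2: The eigenvalues of $S$.} We claim that there are functions $\delta_i\geq0$ with
\begin{equation}\label{dimension}
S\leq\Big(\frac{\tr S}{d}+\delta_i\Big)I,\qquad\int_{E_i(R,M)}\delta_i\to0\quad\text{for all }R,M.
\end{equation}
Where $\xi\neq0$, let $e=\xi/|\xi|$ and $A'=A|_{e^\perp}$. Differentiating the identity $\si_j(A+te\otimes e)=\si_j(A)+t\si_{j-1}(A')$ with respect to $A$, we find
\[
Se=0,\qquad S|_{e^\perp}=|\xi|^2T_{j-2}(A'),\qquad\frac{\tr S}{d}=|\xi|^2\si_{j-2}(A').
\]
For $j=2$, \eqref{dimension} therefore holds with $\delta_i=0$. For $j\geq3$, Lemma \ref{algebra} with $m=j-2$ allows us to take
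\[
\delta_i=C\big(|\xi|^3\si_{j-3}(A)\big)^{1/2}\,\si_{j-1}(A)^{1/4}\,T_{j-1}(A)(\xi,\xi)^{1/4}.
\]
Since $3\leq k-(j-3)$, estimate \eqref{mixed} shows that $|\xi|^3\si_{j-3}(A)$ and $\si_{j-1}(A)$ have bounded integrals over $E_i(R,M)$. The claim follows from H\"older's inequality and $(H_j)$.

\emph{Step 3: Monotonicity.} Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. Put $\chi_M=\chi(h/M)$. In view of \eqref{trace} and Theorem \ref{thm:known}(ii), we may assume that
\[
\chi_M\tr S\,dx\wto\nu_M\qquad\text{as }i\to\infty,\text{ for every }M\in\mathbb N.
\]
The measures $\nu_M$ increase to a measure $\nu$. By \eqref{trace} and the rescaled form of Theorem \ref{thm:known}(ii), for $R\geq1$,
\begin{equation}\label{growth}
\nu(B_R)\leq CR^{N-2j+2}\Big(\fint_{B_{2R}}|U+V|\Big)^{j-1}\leq CR^{N-2j+2}.
\end{equation}
In the last step we used that the averages of the positive superharmonic function $-(U+V)$ decrease with the radius.

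Let $\eta$ be smooth and non-increasing, with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Put $Y(x)=\eta(|x|/R)\,x$. By \eqref{trace} and \eqref{mixed},
\[
\int|S(D\chi_M,Y)|\leq\frac{CR}{M}\int_{B_{2R}}|Dh|\,\si_{j-1}\big(D^2(h+\psi)\big)\leq\frac{C_R}{M},
\]
where $C_R$ is independent of $i$ and $M$. Integration by parts and \eqref{div} then give
\[
\limsup_{i\to\infty}\int\chi_M\,S:DY\leq\frac{C_R}{M}.
\]
On the other hand, since $\eta'\leq0$, \eqref{dimension} implies
\[
S:DY=\eta\tr S+\frac{|x|}{R}\,\eta'\,S\Big(\frac{x}{|x|},\frac{x}{|x|}\Big)\geq\Big(\eta+\frac{|x|}{dR}\,\eta'\Big)\tr S-C\delta_i.
\]
We let $i\to\infty$ and then $M\to\infty$. For $J(R)=\int\eta(|x|/R)\,d\nu$, the result is $d\,J(R)\leq RJ'(R)$. Thus $R^{-d}J(R)$ is non-decreasing. By \eqref{growth} it is $O(R^{1-j})$ as $R\to\infty$, and so it vanishes identically. Hence $\nu=0$, which by \eqref{trace} gives $(H_{j-1})$.

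\emph{Step 4: Conclusion.} We have arrived at $(H_1)$, that is, $\int_{E_i(R,M)}|\xi|^2\to0$. Since $0<u/h<1$ and $Dh$ is bounded in $\Lloc$,
\[
\limsup_{i\to\infty}\int_{B_R}\Big|D\Big(\chi_M\frac uh\Big)\Big|\leq\frac{C_R}{M}.
\]
As $i\to\infty$ and then $M\to\infty$, the functions $\chi_Mu/h$ converge to $U/(U+V)$ in $\Lloc$. Therefore $U/(U+V)$ has vanishing distributional gradient, and the theorem follows.
\end{proof}

\section{Blow-up at the poles}\label{sec:blowup}

In this section we prove Theorem \ref{thm:max}. By homogeneous extension, it is enough to consider $\bbR^N$. The statement is local, so after subtracting the same constant from $u$ and $v$ we may assume that both are negative on a ball $\Om$. For $t>0$ put
\[
w_t=\max\{u,tv\},\qquad Z=\{u=v=-\infty\}.
\]
Let $\la_Z$ be the restriction of $\la$ to $Z$. For a Radon measure $\nu$, write $\Theta[\nu]$ for the density with respect to $\la_Z$ of the absolutely continuous part of $\nu$. We abbreviate
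\[
\Theta_u=\Theta[\mu_k[u]],\qquad\Theta_v=\Theta[\mu_k[v]],\qquad\Theta_t=\Theta[\mu_k[w_t]].
\]
By assumption, $\Theta_u,\Theta_v\geq1$ almost everywhere with respect to $\la_Z$.

\begin{prop}\label{poles}
Let $t_1\neq t_2$ be positive. For $\la_Z$-almost every $x$, the inequality $\Theta_t(x)\geq\min\{1,t^k\}$ holds for at least one $t\in\{t_1,t_2\}$.
\end{prop}

\begin{proof}
Put $h=u+v$ and $\psi=-\sqrt{uv}$. Let $\nu_0$ be the restriction of $\mu_k[h+\psi]$ to $\{h>-\infty\}$. This set is disjoint from $Z$, so $\Theta[\nu_0]=0$. By the differentiation theorem for Radon measures \cite[Ch. 2]{Mat95}, for $\la_Z$-almost every $x$ we have
\begin{equation}\label{density}
\big|\nu-\Theta[\nu](x)\la_Z\big|(B_r(x))=o\big(\la_Z(B_r(x))\big)\qquad\text{as }r\to0,
\end{equation}
where $\nu$ is any of the measures $\mu_k[u]$, $\mu_k[v]$, $\mu_k[w_{t_1}]$, $\mu_k[w_{t_2}]$, $\nu_0$. Fix such a point $x\in Z$ with $\Theta_u(x),\Theta_v(x)\geq1$ and $\Theta[\nu_0](x)=0$. We may assume $x=0$ and $B_{r_0}\Subset\Om$. From now on all densities are evaluated at $0$.

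\emph{Step 1: Choice of scales.} Let $\bar u_r,\bar v_r$ be the averages of $u,v$ over $B_r$, and define the continuous function
\[
\omega(r)=\fint_{B_r}|u-\bar u_r|+|v-\bar v_r|.
\]
For $r/2\leq\varrho\leq r$ we have
\begin{equation}\label{telescope}
|\bar u_\varrho-\bar u_r|+|\bar v_\varrho-\bar v_r|\leq2^N\omega(r).
\end{equation}
Since $\bar u_r\to u(0)=-\infty$ as $r\to0$, the function $r^{-\alpha}\omega(r)$ cannot be bounded. Let $r_i$ maximize it on $[r_0/i,r_0]$. Then $r_i\to0$, $\omega_i:=\omega(r_i)>0$ for large $i$, and
\[
\omega(Rr_i)\leq R^\alpha\omega_i\qquad\text{for }1\leq R\leq r_0/r_i.
\]
Put
\[
u_i(x)=\frac{u(r_ix)}{\omega_i},\qquad v_i(x)=\frac{v(r_ix)}{\omega_i},\qquad a_i=\fint_{B_1}u_i,\qquad b_i=\fint_{B_1}v_i.
\]
Summing \eqref{telescope} over dyadic radii, we obtain
\[
\fint_{B_R}|u_i-a_i|+|v_i-b_i|\leq CR^\alpha\qquad\text{for }1\leq R\leq r_0/r_i.
\]
Along a subsequence, $u_i-a_i\to U$ and $v_i-b_i\to V$ in $\Lloc(\bbR^N)$. The limits are $k$-convex and satisfy the same growth bound. They have mean zero on $B_1$, and $\fint_{B_1}|U|+|V|=1$. In particular, they are not both constant.

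\emph{Step 2: The tangent measure.} For a measure $\nu$, let
\[
\nu^{(i)}(E)=r_i^{2k-N}\omega_i^{-k}\,\nu(r_iE).
\]
Then $\mu_k[u]^{(i)}=\mu_k[u_i]\wto\mu_k[U]$. Since $\la_Z^{(i)}\leq\mu_k[u_i]$, we may assume that $\la_Z^{(i)}$ converges weakly to a Radon measure $\la_\infty$. By \eqref{density},
\begin{equation}\label{tangent}
\begin{gathered}
\mu_k[U]=\Theta_u\la_\infty,\qquad\mu_k[V]=\Theta_v\la_\infty,\qquad\nu_0^{(i)}\wto0,\\
\mu_k[\max\{u_i,tv_i\}]\wto\Theta_t\la_\infty\qquad\text{for }t\in\{t_1,t_2\}.
\end{gathered}
\end{equation}
By Lemma \ref{liouville}, $\la_\infty\neq0$.

It is now enough to prove the following claim: for some $t\in\{t_1,t_2\}$ and suitable constants $c_i$, a subsequence of $\max\{u_i,tv_i\}-c_i$ converges in $\Lloc$ to $U$ or to $tV$. Indeed, \eqref{tangent} and Theorem \ref{thm:known}(i) then give $\Theta_t=\Theta_u\geq1$ or $\Theta_t=t^k\Theta_v\geq t^k$.

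\emph{Step 3: The sequence $(a_i,b_i)$ is unbounded.} Since $t_1\neq t_2$, there is $t\in\{t_1,t_2\}$ such that $a_i-tb_i\to\pm\infty$ along a subsequence. If the limit is $+\infty$, then
\[
\max\{u_i,tv_i\}-a_i=\max\big\{u_i-a_i,\ t(v_i-b_i)-(a_i-tb_i)\big\}\to U
\]
in $\Lloc$, because $v_i-b_i$ is locally bounded above. If the limit is $-\infty$, then in the same way $\max\{u_i,tv_i\}-tb_i\to tV$.

\emph{Step 4: The sequence $(a_i,b_i)$ is bounded.} We may assume that $u_i\to U_0$ and $v_i\to V_0$, where $U_0-U$ and $V_0-V$ are constants. By \eqref{tangent}, neither $U_0$ nor $V_0$ is identically zero. We verify \eqref{hyp} for suitable mollifications of $u_i$ and $v_i$.

Let $u_{i,\ep},v_{i,\ep}$ be the mollifications at scale $\ep$, and put
\[
h_{i,\ep}=u_{i,\ep}+v_{i,\ep},\qquad\Psi_{i,\ep}=h_{i,\ep}-\sqrt{u_{i,\ep}v_{i,\ep}}.
\]
Fix $i$, $M$ and $R<r_0/r_i$. As $\ep\downarrow0$, the compact sets $K_\ep=\bar B_R\cap\{h_{i,\ep}\geq-M\}$ decrease to $K=\bar B_R\cap\{u_i+v_i\geq-M\}$. Also, $\mu_k[\Psi_{i,\ep}]\wto\mu_k[h+\psi]^{(i)}$. Hence, for every small $\ep_0>0$,
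\[
\limsup_{\ep\to0}\mu_k[\Psi_{i,\ep}](K_\ep)\leq\limsup_{\ep\to0}\mu_k[\Psi_{i,\ep}](K_{\ep_0})\leq\mu_k[h+\psi]^{(i)}(K_{\ep_0}).
\]
As $\ep_0\to0$, the right-hand side tends to $\mu_k[h+\psi]^{(i)}(K)\leq\nu_0^{(i)}(\bar B_R)$. By \eqref{tangent}, this bound tends to zero as $i\to\infty$. A diagonal argument over integer values of $R$ and $M$ now gives $\ep_i\to0$ such that $u_{i,\ep_i}\to U_0$, $v_{i,\ep_i}\to V_0$, and these sequences satisfy \eqref{hyp}.

By Theorem \ref{thm:rigid}, $U_0$ is a positive multiple of $V_0$. Therefore the limit $\max\{U_0,tV_0\}$ of $\max\{u_i,tv_i\}$ equals $U_0$ or $tV_0$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
By Proposition \ref{poles}, the sets $\{\Theta_t<\min\{1,t^k\}\}$, $t>0$, are pairwise disjoint up to $\la_Z$-null sets. Hence all but countably many of them are $\la_Z$-null. Since $u,v<0$, the sets $\{u=tv\}\setminus Z$ are pairwise disjoint, and all but countably many of them are $\la$-null.

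Let $t$ lie outside both exceptional sets. Then the inequality
\[
\mu_k[w_t]\geq\min\{1,t^k\}\,\la
\]
holds on $Z$ by the choice of $t$. It holds on $\{u>tv\}$ and on $\{u<tv\}$ by Proposition \ref{locality}, and the remaining set is $\la$-null. We let $t\to1$ through such values and apply Theorem \ref{thm:known}(i).
\end{proof}

\section{The Dirichlet problem}\label{sec:comp}

By homogeneous extension, Theorem \ref{thm:known}(i), Proposition \ref{locality}, the Harnack inequality and the compactness properties of Section \ref{sec:prelim} carry over to the sphere. There we mollify by averaging over rotations close to the identity.

\begin{proof}[Proof of Theorem \ref{thm:comp}]
In the Euclidean case, let $\ell=1$ and $\rho=|x|^2-C$. In the spherical case, rotate so that $\ell:=x_{n+1}$ is positive on $\bar D$, and let $\rho=1-C\ell$, so that $\tau[\rho]=\bar g$. In both cases we choose $C$ so large that $\rho\leq-1$ on $D$. Then $\rho$ is $k$-convex and $\mu_k[\rho]\geq dx$, where $dx$ denotes the volume measure.

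Fix $\ep>0$ and put $w=\max\{u,v+\ep\rho\}$. By (2), $w=u$ outside a compact set $K\subset D$. By (1),
\[
\mu_k[v+\ep\rho]\geq\mu_k[u]+\ep^k\,dx,
\]
and Theorem \ref{thm:max} gives $\mu_k[w]\geq\mu_k[u]$.

Let $\phi\in C_c^\infty(D)$ be equal to $1$ near $K$. We claim that
\begin{equation}\label{mass}
\int\phi\,\ell\,\big(d\mu_k[w]-d\mu_k[u]\big)=0.
\end{equation}
By mollification we may assume that $u,w$ are smooth and that $z=w-u$ is supported in the interior of $\{\phi=1\}$. The difference of the two densities is then $\bar T:D^2z$, respectively $\bar T:\tau[z]$, where $\bar T$ is an average of Newton tensors. This tensor is divergence-free; on the sphere this holds because $\tau[u]$ and $\tau[w]$ are Codazzi tensors. Since $D^2\ell=0$, respectively $\tau[\ell]=0$, two integrations by parts give \eqref{mass}.

As $\ell>0$, it follows that $\mu_k[w]=\mu_k[u]$. On the set $G=\{v+\ep\rho>u\}\subset K$, Proposition \ref{locality} now yields
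\[
\mu_k[u]=\mu_k[v+\ep\rho]\geq\mu_k[u]+\ep^k\,dx.
\]
Hence $G$ has volume zero. By subharmonicity (of the extensions, in the spherical case), $u\geq v+\ep\rho$ everywhere. Finally, we let $\ep\to0$.
\end{proof}

In the next two lemmas and the proof of Theorem \ref{thm:well}, $D$ is as in that theorem. We now let $\rho$ denote a negative $k$-convex function on $D$ with zero boundary values and $\mu_k[\rho]\geq dx$. In $\bbR^N$ it is provided by Theorem \ref{thm:TW}. On $\cC_\theta$ we take $\rho=1-x_{n+1}/\cos\theta$.

\begin{lemma}\label{apriori}
Let $z_j$ be $k$-convex in $D$ with zero boundary values. Suppose the measures $\mu_k[z_j]$ have bounded masses and are supported in a fixed compact set $K\subset D$. Then $z_j$ is bounded in $\Lloc(D)$, and $C\rho\leq z_j\leq0$ outside a fixed compact subset of $D$, with $C$ independent of $j$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:comp}, $z_j\leq0$. Choose compact sets $K_1,K_2\subset D$ with $K\subset\operatorname{int}K_1$ and $K_1\subset\operatorname{int}K_2$, and put $m_j=\int_{K_2}|z_j|$. By \eqref{harnack}, $z_j\geq-Cm_j$ in a fixed neighbourhood of $\partial K_1$. Applying Theorem \ref{thm:comp} on $D\setminus K_1$, we obtain $z_j\geq Cm_j\rho$ there, with a larger constant $C$.

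It remains to bound $m_j$. If $m_j\to\infty$ along a subsequence, then a further subsequence of $z_j/m_j$ converges in $\Lloc$ to a $k$-convex function $z$. This function has zero boundary values, $\mu_k[z]=0$ and $\int_{K_2}|z|=1$. This contradicts Theorem \ref{thm:comp}.
\end{proof}

Theorem \ref{thm:max} makes Perron's method available for measure data. We use it to prove existence on caps.

\begin{lemma}\label{perron}
Let $\mu$ be a Radon measure on $\cC_\theta$, $\theta\in(0,\pi/2)$. Suppose there is a $k$-convex function $z$ with zero boundary values and $\mu_k[z]\geq\mu$. Then for each $\varphi\in C(\partial\cC_\theta)$ there is a $k$-convex function $s$ with $\mu_k[s]=\mu$ and boundary values $\varphi$.
\end{lemma}

\begin{proof}
Let $\Lambda\subset\bbR^{n+1}$ be the open cone over $\cC_\theta$, and let $\hat\mu=r^{n-k}dr\otimes\mu$. Denote by $\mathcal L^+$ and $\mathcal L^-$ the sets of linear functions that are $\geq\varphi$, respectively $\leq\varphi$, on $\partial\cC_\theta$. The function $x_{n+1}$ is a positive constant on $\partial\cC_\theta$. For each $y\in\partial\cC_\theta$ there is a linear function that vanishes at $y$ and is positive on $\partial\cC_\theta\setminus\{y\}$. Therefore
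\begin{equation}\label{barrier}
\inf_{L\in\mathcal L^+}L=\varphi=\sup_{L\in\mathcal L^-}L\qquad\text{on }\partial\cC_\theta.
\end{equation}

Let $\mathcal S$ be the family of $k$-convex functions $v$ on $\Lambda$ such that $\mu_k[v]\geq\hat\mu$ and $v\leq L$ for all $L\in\mathcal L^+$. Since $z\leq0$, it contains $L+\hat z$ for every $L\in\mathcal L^-$. By Theorem \ref{thm:max}, it is closed under finite maxima. By Choquet's lemma, the upper semicontinuous regularization $u$ of $\sup\mathcal S$ is thus the $\Lloc$ limit of an increasing sequence in $\mathcal S$, and so $u\in\mathcal S$. The family $\mathcal S$ is invariant under $v\mapsto t^{-1}v(t\,\cdot)$, hence $u$ is $1$-homogeneous. Its restriction $s$ to $\cC_\theta$ has boundary values $\varphi$ by \eqref{barrier}.

It remains to show that $\mu_k[u]=\hat\mu$ in every ball $B\Subset\Lambda$ with $\hat\mu(\partial B)=0$. Let $\varphi_j\in C(\partial B)$ decrease to $u|_{\partial B}$, and let the balls $B_j\Subset B$ increase to $B$. By Theorem \ref{thm:TW}, there are $k$-convex functions $f_j$ in $B$ with $\mu_k[f_j]=1_{B_j}\hat\mu$ and boundary values $\varphi_j$. By Theorem \ref{thm:comp}, $u\leq f_{j+1}\leq f_j$. The limit $f\geq u$ satisfies $\mu_k[f]=\hat\mu$ in $B$, and $\limsup_{x\to y}f(x)\leq u(y)$ for $y\in\partial B$.

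Define $\tilde u=f$ in $B$ and $\tilde u=u$ elsewhere. This function is upper semicontinuous. It is $k$-convex, because a polynomial touching $\tilde u$ from above at a point of $\partial B$ also touches $u$. Since $\hat\mu(\partial B)=0$, we have $\mu_k[\tilde u]\geq\hat\mu$. By the maximum principle, $\tilde u\leq L$ for $L\in\mathcal L^+$. Thus $\tilde u\in\mathcal S$, and $u=f$ in $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:well}]
Uniqueness follows from Theorem \ref{thm:comp}, and existence in $\bbR^N$ is Theorem \ref{thm:TW}.

For existence on $\cC_\theta$, choose a compact set $K$ and $M>0$ with $\mu\leq1_K\mu+M^kdx$. Approximate $1_K\mu$ weakly by smooth densities supported in a fixed compact set. For each of them, Lemma \ref{perron} applies with a multiple of $\rho$ as subsolution and gives a solution with zero boundary values. By Lemma \ref{apriori}, a subsequence of these solutions converges to a function $z$ with $\mu_k[z]=1_K\mu$ and zero boundary values. We then apply Lemma \ref{perron} with the subsolution $z+M\rho$.

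For the stability statement, choose $K$ and $M$ with $\mu_j\leq1_K\mu_j+M^kdx$ for all $j$. Let $u_j$, $z_j$ and $u_0$ be the solutions with data $(\mu_j,\varphi)$, $(1_K\mu_j,0)$ and $(0,\varphi)$, respectively. By Theorem \ref{thm:comp},
\[
u_0+z_j+M\rho\leq u_j\leq u_0.
\]
By Lemma \ref{apriori}, the sequence $u_j$ is relatively compact in $\Lloc$, and each of its limit points has boundary values $\varphi$. By Theorem \ref{thm:known}(i), each limit point has Hessian measure $\mu$, so it equals $u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entire}]
Let $\mu_k[u]=\mu_k[v]=\mu$ and normalize $\sup u=\sup v=0$. Write $W^\nu=W^\nu(\cdot,\infty)$. Letting $R\to\infty$ in Theorem \ref{thm:known}(iii), we obtain the global estimate (cf. \cite{PV08})
\begin{equation}\label{wolff}
H^{-1}W^{\mu_k[f]}\leq-f\leq HW^{\mu_k[f]}
\end{equation}
for every $k$-convex function $f$ on $\bbR^N$ with $\sup f=0$.

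Fix $R$ and let $\mu^R$ be the restriction of $\mu$ to $\bbR^N\setminus B_R$. For integers $m>1$, solve the Dirichlet problem on $B_m$ with measure $1_{B_{m-1}}\mu^R$ and zero boundary values. By Theorem \ref{thm:comp}, these solutions decrease to a function $z_R$ with $u\leq z_R\leq0$ and $\mu_k[z_R]=\mu^R$. In particular, $\sup z_R=0$.

We have $W^\mu\leq W^{\mu-\mu^R}+W^{\mu^R}$, and the first term tends to zero at infinity because $k<N/2$. Hence, for every $\ep>0$, \eqref{wolff} gives
\[
u\geq H^2z_R-\ep\geq v+H^2z_R-\ep
\]
outside a compact set. By Theorem \ref{thm:comp} on large balls, $u\geq v+H^2z_R$ everywhere. At each point where $W^\mu$ is finite, and thus almost everywhere, $W^{\mu^R}\to0$ as $R\to\infty$ by dominated convergence. By \eqref{wolff}, $z_R\to0$ at these points. Therefore $u\geq v$, and by symmetry $u=v$.
\end{proof}

\begin{thebibliography}{MWW25}

\bibitem[All72]{All72} W. K. Allard, \textit{On the first variation of a varifold}, Ann. of Math. \textbf{95}(1972): 417--491.

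\bibitem[BT87]{BT87} E. Bedford, B. A. Taylor, \textit{Fine topology, \v Silov boundary, and $(dd^c)^n$}, J. Funct. Anal. \textbf{72}(1987): 225--251.

\bibitem[Ber69]{Ber69} C. Berg, \textit{Corps convexes et potentiels sph\'eriques}, Mat.-Fys. Medd. Danske Vid. Selsk. \textbf{37}(1969), 64 pp.

\bibitem[B\l o03]{Blo03} Z. B\l ocki, \textit{Uniqueness and stability for the complex Monge-Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. \textbf{52}(2003): 1697--1701.

\bibitem[CNS85]{CNS85} L. Caffarelli, L. Nirenberg, J. Spruck, \textit{The Dirichlet problem for nonlinear second order elliptic equations, III: Functions of the eigenvalues of the Hessian}, Acta Math. \textbf{155}(1985): 261--301.

\bibitem[Ceg04]{Ceg04} U. Cegrell, \textit{The general definition of the complex Monge-Amp\`ere operator}, Ann. Inst. Fourier \textbf{54}(2004): 159--179.

\bibitem[DHK26]{DHK26} E. Dare, D. Hug, M. Kiderlen, \textit{A variational criterion for the mixed Christoffel-Minkowski problem}, arXiv:2612.31245, (2026).

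\bibitem[Fir67]{Fir67} W. J. Firey, \textit{The determination of convex bodies from their mean radius of curvature functions}, Mathematika \textbf{14}(1967): 1--13.

\bibitem[G\aa r59]{Gar59} L. G\aa rding, \textit{An inequality for hyperbolic polynomials}, J. Math. Mech. \textbf{8}(1959): 957--965.

\bibitem[GM03]{GM03} P. Guan, X.-N. Ma, \textit{The Christoffel-Minkowski problem. I. Convexity of solutions of a Hessian equation}, Invent. Math. \textbf{151}(2003): 553--577.

\bibitem[GMZ06]{GMZ06} P. Guan, X.-N. Ma, F. Zhou, \textit{The Christoffel-Minkowski problem. III. Existence and convexity of admissible solutions}, Comm. Pure Appl. Math. \textbf{59}(2006): 1352--1376.

\bibitem[H\"or94]{Hor94} L. H\"ormander, \textit{Notions of convexity}, Progress in Mathematics 127, Birkh\"auser, Boston, 1994.

\bibitem[HIS25]{HIS25} Y. Hu, M. N. Ivaki, J. Scheuer, \textit{Capillary Christoffel-Minkowski problem}, arXiv:2504.09320, (2025).

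\bibitem[Lab02]{Lab02} D. A. Labutin, \textit{Potential estimates for a class of fully nonlinear elliptic equations}, Duke Math. J. \textbf{111}(2002): 1--49.

\bibitem[Mat95]{Mat95} P. Mattila, \textit{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, Cambridge, 1995.

\bibitem[MWW25]{MWW25} X. Mei, G. Wang, L. Weng, \textit{The capillary Minkowski problem}, Adv. Math. \textbf{469}(2025): 110230.

\bibitem[PV08]{PV08} N. C. Phuc, I. E. Verbitsky, \textit{Quasilinear and Hessian equations of Lane-Emden type}, Ann. of Math. \textbf{168}(2008): 859--914.

\bibitem[Pre87]{Pre87} D. Preiss, \textit{Geometry of measures in $\bbR^n$: distribution, rectifiability, and densities}, Ann. of Math. \textbf{125}(1987): 537--643.

\bibitem[Rei73]{Rei73} R. C. Reilly, \textit{On the Hessian of a function and the curvatures of its graph}, Michigan Math. J. \textbf{20}(1973): 373--383.

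\bibitem[Sch14]{Sch14} R. Schneider, \textit{Convex bodies: the Brunn-Minkowski theory}, second expanded edition, Cambridge University Press, Cambridge, 2014.

\bibitem[TW97]{TW97} N. S. Trudinger, X.-J. Wang, \textit{Hessian measures I}, Topol. Methods Nonlinear Anal. \textbf{10}(1997): 225--239.

\bibitem[TW99]{TW99} N. S. Trudinger, X.-J. Wang, \textit{Hessian measures II}, Ann. of Math. \textbf{150}(1999): 579--604.

\bibitem[TW02]{TW02} N. S. Trudinger, X.-J. Wang, \textit{Hessian measures III}, J. Funct. Anal. \textbf{193}(2002): 1--23.

\bibitem[Wan09]{Wan09} X.-J. Wang, \textit{The $k$-Hessian equation}, in: Geometric analysis and PDEs, Lecture Notes in Math. 1977, Springer, 2009, 177--252.

\end{thebibliography}
\end{document}
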